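\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\newcommand{\R}{\mathbb R}
\newcommand{\bX}{\mathbf X}
\newcommand{\bD}{\mathbf D}
\newcommand{\vH}{\mathcal H}
\newcommand{\vK}{\mathcal K}
\newcommand{\vG}{\mathcal G}
\newcommand{\vR}{\mathcal R}
\newcommand{\vE}{\mathcal E}
\newcommand{\vF}{\mathcal F}
\newcommand{\sm}{\mathsf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\renewcommand{\i}{\mathrm i}
\renewcommand{\d}{\mathrm d}
\newcommand{\wt}{\widetilde}
\newcommand{\Pcl}{P_{\rm cl}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\err}{err}
\DeclarePairedDelimiter\inp\langle\rangle
\DeclarePairedDelimiter\norm\lVert\rVert
\newcommand\Step[1]{\par\medskip\noindent\textbf{#1}.\enspace}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
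\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{cond}[thm]{Condition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Completeness with local singularities]{Asymptotic completeness for time-periodic $N$-body Schr\"odinger operators with local singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove asymptotic completeness for any number of particles of dimension $n\geq2$ with time-periodic short-range interactions that may be locally singular. The interactions are smooth in time and at spatial infinity. Locally we impose only form bounds, which admit Yukawa potentials, singularities $|y|^{-\beta}$ with $\beta<2$, and square wells. The result applies to the AC-Stark model with arbitrary masses, charges and field strength. For $C^2$ potentials Skibsted showed that the wave operator subspace consists of the scattering states of finite asymptotic energy. In our class it consists of all scattering states. The singularities are handled by a frequency localization bound for the resolvent of Howland's Hamiltonian. This bound holds in every dimension, also for Coulomb systems, and shows that on a dense set of states the energy grows slower than any power of time.
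\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A periodic force can pump energy into a many-particle system, whereas the standard proofs of $N$-body asymptotic completeness begin by fixing the energy. In this paper we prove completeness for periodically driven systems of any number of particles in dimension at least two. The interactions are short-range and may be singular at short distances.

\subsection{The time-independent model}
Consider $N$ particles in $\R^n$ whose pair-potentials decay like $|y|^{-1-\mu}$, $\mu>0$. In the centre of mass frame and in the mass metric, the Hamiltonian is $p^2+\sum_{i<j}V_{ij}(x_i-x_j)$. Completeness says that every state orthogonal to the bound states breaks up into freely moving bound clusters. It was proved by Sigal and Soffer \cite{SS}, see also \cite{Gr,Yaf,De,DG}. Local singularities are harmless in this theory. Energy conservation controls the momentum, and the observables can be chosen so that they do not see the singularities.

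\subsection{Particles in a time-periodic field}
Let the particles be charged, and add a homogeneous electric field $E(t)$ of period one and mean zero. A periodic Galilean transformation, see \cite{MS} and \cite[Subsection 1.2]{Sk}, turns the Hamiltonian into
\begin{equation}\label{eq:phys}
H(t)=p^2+\sum_{i<j}V_{ij}\big(x_i-x_j+q_i(t)-q_j(t)\big),
\end{equation}
where $q_j$ is the periodic motion of the $j$th particle in the field alone. Thus the singularities move.

Let $U(t,t')$ be the dynamics, and let $\vH_{\rm pp}$ be the pure point subspace of $U(1,0)$. Let $\vH^\pm_{\rm wave}$ be the direct sum of the ranges of the channel wave operators, and put
\[
\vH^\pm_{\rm ener}=\Big\{\psi\perp\vH_{\rm pp}\ \Big|\ \lim_{E\to\infty}\limsup_{t\to\pm\infty}\norm{\one(p^2>E)U(t,0)\psi}=0\Big\}.
\]
The main theorem of Skibsted \cite{Sk} states, for a class of $C^2$ short-range potentials, that
\begin{equation}\label{eq:Sk}
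\vH^\pm_{\rm wave}=\vH^\pm_{\rm ener}.
\end{equation}
That paper leaves open whether the energy of a scattering state can escape to infinity, and it formulates as a conjecture the completeness relation
\begin{equation}\label{eq:AC}
\vH^\pm_{\rm wave}=\vH_{\rm pp}^\perp.
\end{equation}

\subsection{Results for the physical model}
We prove \eqref{eq:AC} for all $N$ and all $n\geq2$ when $E(t)$ is smooth and each $V_{ij}$ is a short-range symbol plus a compactly supported singular part. For example, we allow
\[
V_{ij}(y)=g_{ij}|y|^{-\beta}\e^{-|y|},\qquad \beta<2,\quad g_{ij}\in\R,
\]
as well as every compactly supported $V_{ij}\in L^p$ with $p>n$. The masses and charges are arbitrary. No smallness is assumed, and there is no hypothesis on thresholds or eigenfunctions. Undoing the Galilean transformation as in \cite[Subsection 1.3]{Sk} gives completeness for the original model.

Compared with \eqref{eq:Sk}, this removes both the finite energy restriction and the local regularity. Our theorem does not contain \eqref{eq:Sk}, and it does not settle the conjecture in the whole class of \cite{Sk}. It leaves out $n=1$, time-dependence of finite smoothness, and tails with only two derivatives. For unscreened Coulomb tails we prove only the energy bound, Theorem \ref{thm:energy}.

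\subsubsection{Remarks on the proof}
The first task is to show that the energy grows slower than any power of time, with rapidly decaying tails. For singular potentials such tails cannot be expressed in terms of $p$, since even the most regular solutions have momentum distributions with power decay. We measure energy instead by the time frequency $\i\partial_t$, which commutes with all spatial operations.

The second observation is geometric. Fragments that leave a small region have small relative angular momentum. In dimension at least two their direction of flight is therefore spread out, and with high probability they never collide again. Consequently a state orthogonal to all clustering states emits no fragments, although its clusters may still merge. Merging cannot raise the speed, so such a state spreads sublinearly. Periodicity then forces it to be bound.

\subsection{Related literature and organization of the paper}
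Completeness for $N=2$ is due to Yajima \cite{Yaj1}, who used the Hamiltonian of Howland \cite{Ho}. Korotyaev \cite{Ko} and Nakamura \cite{Na} treated $N=3$ under strong conditions, and Yajima \cite{Yaj2} treated all $N$ for small potentials and $n\geq3$. M{\o}ller and Skibsted \cite{MS} developed the spectral theory of \eqref{eq:phys}, including Coulomb singularities, see also \cite{Ad2}. For fields of nonzero mean we refer to \cite{Ad1}. Bourgain \cite{Bo} proved subpolynomial growth of Sobolev norms for a single smooth time-dependent potential. For one particle, decompositions into a free wave and a weakly bound part are studied in \cite{LS,StS}, and wave packet transforms are used in \cite{YK}.

The convex functions of Section \ref{sec:geom} are those of Graf \cite{Gr} and Yafaev \cite{Yaf}. Section \ref{sec:pp} is modelled on Derezi\'nski's treatment of zero asymptotic velocity \cite{De,DG} and on \cite{EV}. Our proofs do not rely on \eqref{eq:Sk} or on the local decay estimates of \cite{MS}.

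The results are stated in Section \ref{sec:results}, and the energy bound is proved in Section \ref{sec:energy}. Section \ref{sec:phase} contains the basic propagation estimates. Sections \ref{sec:cluster} and \ref{sec:loc} carry out the geometric argument. The proofs are completed in Sections \ref{sec:general} and \ref{sec:pp}.

\section{$N$-body Hamiltonians, notation and results}\label{sec:results}

\subsection{Generalized $N$-body Hamiltonians with singular potentials}
Let $\bX$ be a Euclidean space of dimension $d$. Let $\{\bX_a\}$ be a finite family of subspaces that is closed under intersection and contains $\bX_{a_{\min}}=\bX$ and $\bX_{a_{\max}}=\{0\}$. We write $a\le b$ if $\bX_a\supseteq\bX_b$, and we put
\[
\bX_{a\vee b}=\bX_a\cap\bX_b,\quad \bX^a=\bX_a^\perp,\quad \bX_a^c=\bX_a\cap\bX^c,\quad d_a=\dim\bX_a.
\]
The corresponding orthogonal projections of $x$ are $x_a$, $x^a$ and $x_a^c$. We have
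\begin{equation}\label{eq:join}
|x^{a\vee b}|\le C(|x^a|+|x^b|).
\end{equation}
The separation of the clusters of $a$ is measured by $\rho_a(x)=\min_{b\not\le a}|x^b|$, with $\rho_{a_{\max}}=\infty$.

\begin{cond}\label{cond:V}
The function $q:\R\to\bX$ is bounded together with all its derivatives. There are $\mu\in[0,1/2]$ and $\delta\in(0,1)$ such that for $a\neq a_{\min}$ the potential $V_a(t,y)$, $y\in\bX^a$, is a sum $V_a^{\rm r}+V_a^{\rm s}$ of real functions with the following properties.
\begin{enumerate}[(1)]
\item $|\partial_t^j\partial_y^\gamma V_a^{\rm r}(t,y)|\le C_{j\gamma}\inp y^{-1-\mu-|\gamma|}$ for all $j$ and $\gamma$.
\item $V_a^{\rm s}(t,\cdot)$ is integrable and supported in a fixed ball. For $Q=|V_a^{\rm s}|$ and for the distribution $Q=y\cdot\nabla V_a^{\rm s}$ we have, uniformly in $t$,
\[
|\inp{v,Qv}|\le C\norm v_{H^1}^{2-\delta}\norm v^\delta,\qquad v\in C_{\rm c}^\infty(\bX^a).
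\]
\item As a function of $t$ with values in $\mathcal L(H^1,L^2)$, the difference $V_a^{\rm s}(t)-V_a^{\rm s}(0)$ is bounded together with all its derivatives.
\end{enumerate}
\end{cond}

The examples of the introduction satisfy (2) by Sobolev's inequality. For the $L^p$ potentials one first integrates by parts.

\begin{cond}\label{cond:G}
For all $a<c$ and all $b$, the map $\bX_a^c\ni x\mapsto x^b$ does not have rank one.
\end{cond}

For particles in $\R^n$ all these ranks are multiples of $n$. So Condition \ref{cond:G} holds for $n\geq2$, also in the presence of fixed centres and many-body forces.

On $\vH=L^2(\bX)$ we define, as form sums,
\[
H_a(t)=p^2+\sum_{b\le a}V_b\big(t,x^b+q^b(t)\big)=H^a(t)\otimes I+I\otimes p_a^2,\qquad H=H_{a_{\max}}.
\]
Here $H^a$ acts on $\vH^a=L^2(\bX^a)$. The substitution $\wt\psi(t)=\e^{-\i q(t)\cdot p}\psi(t)$ replaces $H(t)$ by
\[
\wt H(t)=p^2+\dot q(t)\cdot p+V(t,x),\qquad V=\sum_bV_b(t,x^b).
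\]
This operator has constant domain, and its $t$-derivatives are bounded from $H^1$ to $L^2$. By the Kato--Yosida theorem \cite[Section XIV.4]{Yo} it generates a dynamics $\wt U(t,t')$. Differentiating $\inp{\wt\psi,\wt H\wt\psi}$ gives
\begin{equation}\label{eq:H1}
\norm{\wt U(t,t')}_{\mathcal L(H^1)}\le C\inp{t-t'}.
\end{equation}
We denote the dynamics of $H$, $H_a$ and $H^a$ by $U$, $U_a$ and $U^a$, and we write $\psi(t)=U(t,0)\psi$. Both conditions are inherited by the subsystems.

\subsubsection{General notation}
We fix a smooth increasing function $\chi_+$ that vanishes on $(-\infty,1]$, equals one on $[2,\infty)$, and has $\sqrt{\chi_+'}$ smooth. We put $\chi_-=1-\chi_+$. On functions of $(t,x,\xi)$ we use the derivative $\bD=\partial_t+2\xi\cdot\nabla_x$.

Most objects depend on a parameter $T\to\infty$. A \emph{power} of $T$ is $T^\beta$ with a fixed $\beta>0$. A quantity is \emph{negligible} if it is $O(T^{-\infty})$. A positive function $u(T)$ is \emph{slow} if $\log u/\log T\to0$. We write $A\lessapprox B$ if $A\le uB$ for some slow $u$. Slow functions that serve as lower thresholds are taken to be at most one.

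\subsection{Results}
The cluster wave operators are the strong limits
\[
W_a^\pm=\lim_{t\to\pm\infty}U(0,t)U_a(t,0).
\]
In the periodic case, the channel wave operators are their restrictions to $u^\alpha\otimes L^2(\bX_a)$, where $a\ne a_{\max}$ and $u^\alpha$ runs through an orthonormal basis of $\vH^a_{\rm pp}$ consisting of eigenvectors of $U^a(1,0)$. Our main result is the following.

\begin{thm}\label{thm:main}
Assume Conditions \ref{cond:V} and \ref{cond:G} with $\mu>0$, and let $q$ and all $V_a$ have period one in $t$. Then the channel wave operators exist and have orthogonal ranges, and
\[
\vH^\pm_{\rm wave}=\vH^\pm_{\rm ener}=\vH_{\rm pp}^\perp.
\]
In particular $U(1,0)$ has no singular continuous spectrum.
\end{thm}

By time reversal it suffices to consider $t\to+\infty$. Most of the proof does not use periodicity. We define the \emph{weakly bound subspace} by
\[
\vH_{\rm wb}=\{\psi\in\vH\mid \norm{\one(|x|\geq\epsilon t)\psi(t)}\to0\text{ for every }\epsilon>0\},
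\]
and we define $\vH^a_{\rm wb}$ in the same way for $U^a$.

\begin{thm}\label{thm:general}
Assume Conditions \ref{cond:V} and \ref{cond:G} with $\mu>0$. Then all $W_a^+$ exist, and
\[
\vH=\bigoplus_aW_a^+\big(\vH^a_{\rm wb}\otimes L^2(\bX_a)\big).
\]
\end{thm}

The energy bound needs neither Condition \ref{cond:G} nor $\mu>0$. In particular it applies to Coulomb systems.

\begin{thm}\label{thm:energy}
Assume Condition \ref{cond:V}. There is a dense set of states $\phi$ such that for all $j$ and all $\epsilon>0$
\[
\norm{p\,\phi(t)}+\norm{\partial_t^j\wt\phi(t)}\le C_{j,\epsilon,\phi}\inp t^\epsilon,\qquad t\geq0.
\]
\end{thm}

\section{Graf's and Yafaev's constructions}\label{sec:geom}

Let $\epsilon>0$ be small. Let $\varepsilon_a$ be independent random variables with smooth densities supported in $[\epsilon^{d_a},2\epsilon^{d_a}]$.

\begin{lemma}\label{lem:Graf}
There are $\delta_0\in(0,1)$, a smooth function $\vR>0$ with $\sqrt{\vR}$ convex, and smooth functions $J_a:\bX\to[0,1]$ with the following properties.
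\begin{enumerate}[i)]
\item $\vR-x^2/2$, $J_a$ and $x\cdot\nabla J_a$ are bounded together with all their derivatives.
\item If $|x^b|\le\delta_0$, then $\vR(x)=\vR(x_b)$ and $J_a(x)=J_a(x_b)$. For all $x$ we have $\vR(x_b)\le\vR(x)$.
\item $J_a=0$ for $\rho_a\le\delta_0$. For $\rho_a\geq2$ we have $J_a=1$ and $\xi\cdot\nabla^2\vR\,\xi\geq\xi_a^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\vR=\frac12\mathbb E\max_a(x_a^2+\varepsilon_a)$, and let $J_a$ be the probability that the maximizing index is $\le a$. The function $\sqrt{2\vR}$ is an $L^2$-norm of positive convex functions, hence convex.

A maximizer $a$ also maximizes $\varepsilon_a-|x^a|^2$, and comparison with $a_{\min}$ gives $|x^a|^2\le\varepsilon_a\le2$. Hence $\vR-x^2/2$ and $J_a$ are smooth functions (convolutions) of the variables $|x^b|^2$, and they do not depend on a variable that exceeds $2$. This gives i).

Let $\delta_0^2=\epsilon^d$ and $|x^b|\le\delta_0$. If a maximizer $a$ had $b\not\le a$, then \eqref{eq:join} would give
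\[
\varepsilon_{a\vee b}-|x^{a\vee b}|^2\geq\epsilon^{d_a-1}-C\epsilon^{d_a}>\varepsilon_a,
\]
a contradiction. So only indices $\geq b$ matter for $|x^b|\le\delta_0$. Likewise only indices $\le a$ matter for $\rho_a>\sqrt2$. Together with convexity this proves ii) and iii).
\end{proof}

\begin{lemma}\label{lem:Yaf}
Let $c\ne a_{\min}$ and $C_0\geq1$. There are $\delta_1\in(0,1)$ and a seminorm $m=m_c$, smooth for $x^c\neq0$, such that $|x^c|\le m\le2|x^c|$ and the following statements hold with $M=M_c=\bD m$.
\begin{enumerate}[i)]
\item If $b\le c$ and $|x^b|\le\delta_1|x^c|$, then $m(x)=m(x_b)$.
\item $\bD M\geq0$. If $a<c$ and $|x^c|\le C_0\rho_a$, then $M^2+m\,\bD M\geq4|\xi_a^c|^2$.
\item For each $x$ with $x^c\ne0$ there is $a<c$ such that $|M|\le4|\xi_a^c|$ and $\rho_a\geq\min(\delta_1|x^c|,\rho_c)$.
\item There is a smooth partition of unity $(\omega_a)_{a<c}$ on $\{x^c\neq0\}$ consisting of functions of $x^c/|x^c|$ with the invariance i). On $\supp\omega_a$ we have $|x_a^c|\geq|x^c|/2$, and $|x^b|\geq\delta_1|x^c|$ whenever $b\le c$ and $b\not\le a$.
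\end{enumerate}
\end{lemma}
\begin{proof}
Put $m^2=\mathbb E\max_{a<c}(1+\varepsilon_a)|x_a^c|^2$, and let $\omega_a$ be the probability that $a$ is the maximizer. A maximizer obeys $|x^a|^2\le\varepsilon_a|x^c|^2\le2\epsilon|x^c|^2$. Smoothness follows as before, now in the variables $\log|x_a^c|$. Let $\delta_1^2=\epsilon^d$. If $b\le c$, $b\not\le a$ and $|x^b|\le\delta_1|x^c|$, then the maximizer $a$ would be beaten by $a\vee b<c$, because $(1+\epsilon^{d_a-1})(1-C\epsilon^{d_a})>1+2\epsilon^{d_a}$. This gives i) and iv).

Take $2\epsilon C_0^2<1$. Near a point with $|x^c|\le C_0\rho_a$ only indices $\le a$ matter, so $m^2-|x_a^c|^2$ is convex there. This gives ii). For iii), let $a$ be the join of all $b\le c$ with $|x^b|<\delta_1|x^c|$. By i) we have $0\ne\nabla m\in\bX_a^c$, and $|\nabla m|\le2$.
\end{proof}

\section{Bound in the high energy region}\label{sec:energy}

In this section only Condition \ref{cond:V} is assumed.

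\subsection{Frequency localization of the resolvent}
Let $\vK^j=L^2(\R;H^j(\bX))$ and $\Omega=\i\partial_t$. Howland's Hamiltonian is the self-adjoint operator $K=\wt H(t)-\Omega$ on $\vK^0$. Its resolvent $R(\varepsilon)=(K-\i\varepsilon)^{-1}$ is given for $\varepsilon>0$ by
\[
(R(\varepsilon)g)(t)=\i\int_{-\infty}^t\e^{-\varepsilon(t-t')}\wt U(t,t')g(t')\,\d t',
\]
and similarly for $\varepsilon<0$. With $E=(\wt H(t)+C)^{-1}$ we have $R(\varepsilon)=E+R(\varepsilon)(\Omega+C+\i\varepsilon)E$. Hence \eqref{eq:H1} yields
\begin{equation}\label{eq:apriori}
\norm{R(\varepsilon)g}_{\vK^1}\le C\varepsilon^{-2}\norm{\inp\Omega g},\qquad 0<|\varepsilon|\le1.
\end{equation}
The operator $\Upsilon=\operatorname{sgn}(\Omega)|\Omega|^{1/2}$ plays the role of the speed. The following result says that it changes by less than any power of $T$ during a time $T$.

\begin{proposition}\label{prop:freq}
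Let $\beta\in(0,1)$ and $j\geq0$. Then $\inp\Omega^j\one_I(\Upsilon)R(\varepsilon)\one_J(\Upsilon)$ is negligible, uniformly for $1/T\le|\varepsilon|\le1$ and for Borel sets with $J\subseteq[-T,T]$ and $\operatorname{dist}(I,J)\geq T^\beta$.
\end{proposition}
\begin{proof}
\Step{I} We may assume that $j=0$ and that $I,J\subseteq[-T,T]$ have diameter at most one. Indeed, general sets are cut into such pieces, and a piece at distance $T'\geq2T$ from the origin is treated with $2T'$ in place of $T$. Let $k\in I$. After taking adjoints we may assume $|k|+1\geq\sup|J|$, so that $|k|\geq T^\beta/3$.

Let $\psi=R(\varepsilon)g$, where $g=\one_J(\Upsilon)g$ has norm one, and put $\Delta=T^\beta/10$. A \emph{cutoff} is an operator $f=\chi((\Upsilon-k)/\Delta)$ with a fixed $\chi\in C_{\rm c}^\infty((-1,1);[0,1])$. All cutoffs annihilate $g$. We write $f\prec f'$ if the function defining $f'$ equals one near the support of $\chi$. Put
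\begin{gather*}
\norm v_\pm=\norm{\inp{p/k}^{\pm1}v},\qquad \sigma=|\varepsilon|+|k|(k^2+x^2)^{-1/2},\\
S(f)=\iint\sigma\big(|f\psi|^2+k^{-2}|\nabla f\psi|^2\big)\,\d x\,\d t.
\end{gather*}
Given $f\prec f'$, we call a quantity \emph{small} if it is $O(T^{-\gamma})S(f')+O(T^{-\infty})$ with some $\gamma>0$ independent of the cutoffs. By \eqref{eq:apriori}, $S(f')$ is bounded by a fixed power of $T$. It therefore suffices to show that $S(f)$ is small. Iteration along a long chain of cutoffs then makes $S(f)$, and hence $f\psi$, negligible.

We use two elementary facts. First, let $B(t)$ be an operator-valued function with bounded derivatives. Then $\one_{I'}(\Upsilon)B\one_{J'}(\Upsilon)$ is negligible when $I'$ and $J'$ are a power of $T$ apart, and $\norm{[f,B]}\le C/(|k|\Delta)$. Hence $[K,f]$ has norm $O(1/\Delta)$ from $\norm\cdot_+$ to $\norm\cdot$, and also from $\norm\cdot$ to $\norm\cdot_-$. Second, $V$ and $x\cdot\nabla V$ are $O(|k|^{2-\delta})$ as forms for $\norm\cdot_+$, and they have bounded $t$-derivatives as forms on $H^1$. In particular
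\begin{equation}\label{eq:coercive}
\norm v_+\le Ck^{-2}\norm{(\wt H+k^2)v}_-.
\end{equation}

\Step{II} Pair the equation $(K-\i\varepsilon)f\psi=[K,f]\psi$ with $k^{-2}\theta f\psi$, where $\theta=\sigma$ or $\theta=|\varepsilon|$, and take the real part. Since $|\nabla\theta|\le\theta$, we find that
\begin{equation}\label{eq:elliptic}
k^{-2}\norm{\theta^{1/2}pf\psi}^2-k^{-2}\inp{f\psi,\theta\Omega f\psi}\quad\text{is small}.
\end{equation}
On the support of $f$ we have $k^2/4\le|\Omega|\le4k^2$. So \eqref{eq:elliptic} settles the case $k<0$.

\Step{III} We proceed by induction on $d$, the case $d=0$ being trivial. In this step we prove the proposition for the Howland Hamiltonian $K_a$ associated with $H_a$, where $a\ne a_{\max}$. We denote its resolvent by $R_a$.

The momentum $p_a$ is conserved. The part $|p_a|\geq4|k|$ is settled by the computation of Step II with $\sigma=1$. On a fibre $p_a=\xi_a$ with $|\xi_a|\le4|k|$ we have
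\[
K_a=\e^{-\i\Phi}K^a\e^{\i\Phi},\qquad\Phi=t\xi_a^2+q(t)\cdot\xi_a.
\]
Up to negligible errors, $\e^{\i\Phi}$ shifts $\Omega$ by $-\xi_a^2+O(|k|T^{\beta/2})$. The $\Omega$-values belonging to $I$ and $J$ are $O(k^2)$, and they differ by at least $|k|T^\beta/C$. The same holds after the shift. The shifted $\Upsilon$-values therefore differ by at least $T^\beta/C$, and the induction hypothesis for $K^a$ applies.

The negligible vectors obtained in this way are negligible in $\vK^1$ as well. To see this, let $v=R_a(\varepsilon)e$, and let $h(\Upsilon)$ be a smooth localization away from the frequencies of $e$. Then
\[
(\wt H_a+k^2)hv=(\Omega+k^2+\i\varepsilon)hv+[K_a,h]v
\]
is negligible in $\vK^{-1}$, and \eqref{eq:coercive} applies.

\Step{IV} Let $k>0$. Let $A$ be the identity or one of the operators
\[
A_\lambda=k^{-1}\operatorname{Re}(\nabla m_\lambda\cdot p),\qquad m_\lambda=(\lambda^2+x^2)^{1/2},\quad\lambda\geq k.
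\]
Commutations with $A_\lambda$ on $\mathcal D(K)\cap\vK^1$ are justified by difference quotients of its flow, which preserves $H^1$. We claim that
\begin{equation}\label{eq:key}
\inp{A\psi,[K,f^2]\psi}\quad\text{is small}.
\end{equation}

Take a partition of unity $\sum j^2=1$ on $\bX$ as follows. One function is supported in $|x|\le2k$. Each of the others is smooth at a dyadic scale $r\geq k$ and is supported in $\{r/2\le|x|\le2r,\ \rho_a\geq r/C\}$ for some $a\neq a_{\max}$. Since $\sum j\nabla j=0$, the quantity in \eqref{eq:key} equals $\sum\inp{jA\psi,[K,f^2]j\psi}$. The term supported in $|x|\le2k$ is small, because $\sigma\geq1/3$ there. In the other terms $K-K_a=O(1/r)$ together with all $t$-derivatives, so we may replace $K$ by $K_a$.

Fix one such term, put $\varepsilon'=\max(|\varepsilon|,k/r)$, and let
\[
v=j\psi,\quad v'=jA\psi,\quad e=(K_a-\i\varepsilon')v,\quad e'=(K_a+\i\varepsilon')v'.
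\]
Then $e\in\vK^0$ and $e'\in\vK^{-1}$, and the term equals $\inp{e',f^2v}-\inp{v',f^2e}$. Choose $f\prec f_1\prec f'$, and let $s_r$ be the norm $\norm{f'\psi}_+$ restricted to $r/2\le|x|\le2r$. We commute $K_a$ through $j$ and $jA$. Each commutator with the kinetic part gains a factor $1/r$, and $\i[V_b,A_\lambda]=-(km_\lambda)^{-1}x^b\cdot\nabla V_b$. Hence, up to negligible errors,
\begin{equation}\label{eq:sources}
\norm{f_1e}+\norm{f_1e'}_-\le C\varepsilon's_r,\qquad\norm{f_1v'}\le Cs_r.
\end{equation}

Cover a neighbourhood of the support of $f$, lying well inside $\{f_1=1\}$, by disjoint intervals $I_l$ of length $\Delta^{1/2}$. Put $e_l=\one_{I_l}(\Upsilon)e$ and $v_l=R_a(\varepsilon')e_l$. By Step III we have $f^2v=\sum_lf^2v_l$, and $v_l$ has its frequencies in the triple of $I_l$, both up to errors that are negligible in $\vK^1$. By \eqref{eq:coercive} we also have $\norm{v_l}_+\le C\norm{e_l}/\varepsilon'$.

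Let $c_l$ be a value of $f^2$ on $I_l$. Since $\inp{e',v_l}=\inp{v',e_l}$, our term equals, up to a negligible error,
\[
\sum_l\big(\inp{e',(f^2-c_l)v_l}-\inp{v',(f^2-c_l)e_l}\big).
\]
On the triple of $I_l$ we have $|f^2-c_l|\le C\Delta^{-1/2}$. By the Cauchy--Schwarz inequality and \eqref{eq:sources}, the sum is bounded by $C\Delta^{-1/2}\varepsilon's_r^2$. Finally $\sum_r\varepsilon's_r^2\le CS(f')$. The negligible errors can be summed over $r$, because they are quadratic in the local norms of $\psi$ and $g$. This proves \eqref{eq:key}.

\Step{V} Since $f^2g=0$, the equation for $\psi$ gives
\[
\inp{A\psi,[K,f^2]\psi}=\inp{\psi,[A,\wt H]f^2\psi}-2\i\varepsilon\inp{f\psi,Af\psi}.
\]
For $A=I$ this shows that $|\varepsilon|\norm{f\psi}^2$ is small. By \eqref{eq:elliptic} so is $|\varepsilon|\norm{f\psi}_+^2$.

Next take $A=A_\lambda$. The main part of $\i[\wt H,A_\lambda]$ is $2k^{-1}p\cdot\nabla^2m_\lambda\,p$. The other parts contribute $O(k^{-\delta})S(f')$ plus negligible terms. Since $\nabla^2m_\lambda\geq\lambda^2m_\lambda^{-3}$, it follows that $k^{-1}\norm{\lambda m_\lambda^{-3/2}pf\psi}^2$ is small. We sum over the $O(\log T)$ dyadic values $\lambda\in[k,kT]$, and we use that $\sigma\le2|\varepsilon|$ for $|x|\geq kT$. This shows that $k^{-2}\norm{\sigma^{1/2}pf\psi}^2$ is small. By \eqref{eq:elliptic} so is $S(f)$.
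\end{proof}

\subsection{Tangential regularity and proof of Theorem \ref{thm:energy}}
Fix $R_0$ large compared with $\sup|q|$ and with the radii of the supports of the $V_b^{\rm s}$. Consider differential operators whose coefficients are bounded together with all derivatives. We call such an operator \emph{tangential} if, for every $b$, it differentiates only along $\bX_b$ in the region $|x^b|\le R_0$. The tangential operators form an algebra.

A family of vectors $w=w_T$ is \emph{tempered} if there is an exponent $C$ such that $\norm{Qw}_{H^1}=O(T^C)$ for every tangential $Q$. When we say tangential or tempered \emph{for $H_a$}, the restriction on $Q$ is imposed only for $b\le a$.

\begin{corollary}\label{cor:tempered}
Let $F(t)$ vanish outside $[-1,2T]$. Suppose that for a fixed $C$ we have $\sup_t\norm{Q\partial_t^j\wt F(t)}=O(T^C)$ for all $j$ and all tangential $Q$. Put
\[
w(t)=\int_{-\infty}^tU(t,t')F(t')\,\d t'.
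\]
Then $w(t)$ and all $\partial_t^j\wt w(t)$ are tempered with a common exponent, uniformly for $t\le2T$. The same holds for each $H_a$.
\end{corollary}
\begin{proof}
Cut $g$ into pieces on unit intervals of $\Upsilon$ and apply Proposition \ref{prop:freq} with $\beta=1/(2j+2)$. This gives
\[
\norm{\inp\Omega^jR(1/T)g}\le C_jT^2\norm{\inp\Omega^{j+1}g}.
\]
Taking $g=\e^{-t/T}\wt F$ and using Sobolev's inequality in $t$, we obtain $\norm{\partial_t^j\wt w(t)}=O(T^{C+3})$ for all $j$.

A tangential operator is a finite sum of terms $c(x)p_a^\gamma$ with $c$ supported in $\rho_a\geq R_0/2$. Near this region all potentials with $b\not\le a$ are smooth. There $v=p_a^\gamma\partial_t^j\wt w$ solves an elliptic equation for $\wt H$. Its right-hand side is bounded in $H^{-1}$ by the source and by the $L^2$-norms of $p_a^{\gamma'}\partial_t^{j'}\wt w$ with $|\gamma'|\le|\gamma|$ and $j'\le j+1$. These norms are controlled by the $H^1$-bounds of order $|\gamma|-1$, and for $\gamma=0$ by the first paragraph. Induction on $|\gamma|$, with difference quotients and nested cutoffs, gives the claim without changing the exponent.
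\end{proof}

We call a state $\phi$ \emph{regular} if $\wt\phi(0)=\int\chi(t)\wt U(0,t)\varphi\,\d t$ for some $\chi\in C_{\rm c}^\infty((-1,0))$ and some Schwartz function $\varphi$. The regular states are dense.

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Let $\phi$ be regular. By Corollary \ref{cor:tempered} we have $\norm{\partial_t^j\wt\phi(t)}\le C_j\inp t^3$ for all $j$. Since $\norm{\wt\phi(t)}$ is constant, interpolation on unit intervals lowers the exponent to any $\epsilon>0$. Finally $\norm{p\phi}^2\le C\norm\phi(\norm{\partial_t\wt\phi}+\norm\phi)$.
\end{proof}

\section{Phase-space propagation estimates}\label{sec:phase}

From now on $\mu>0$, and $\phi$ denotes a regular state.

\subsection{Wave packets}
Let $s$ be a power of $T$, and let $\varphi(z)=C_s\chi_-(|z|/s^{3/2})\e^{-z^2/2s^2}$ be normalized in $L^2(\bX)$. We put
\[
\varphi_{x,\xi}(z)=\e^{\i\xi\cdot z}\varphi(z-x),\quad(\vG\psi)(x,\xi)=(2\pi)^{-d/2}\inp{\varphi_{x,\xi},\psi},\quad\Op(g)=\vG^*g\vG.
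\]
The map $\vG$ is an isometry. We say that $\psi$ is \emph{concentrated} on a phase-space set $Z$ if $\vG\psi$ is negligible outside $Z$. We let $Z^+$ be the set of points within distance $s^2$ in $x$ and $s^{-1/2}$ in $\xi$ of a point of $Z$.

An operator $Q$ is \emph{local} if, for a fixed $C$ and all $j$,
\[
|\inp{\varphi_{x,\xi},Q\varphi_{x',\xi'}}|\le C_jT^C\big(1+|x-x'|/s+s|\xi-\xi'|\big)^{-j}.
\]
Examples are $\Op(g)$ for bounded $g$, multiplication by functions that are smooth at scale $s$, and products of these. By Schur's test, a local operator maps vectors concentrated on $Z$ to vectors concentrated on $Z^+$.

The singularities prevent us from controlling all of $\xi$. Let $a(x)$ be the join of all $b$ with $|x^b|<s^2$, and put $\check\xi=\xi_{a(x)}$. For tempered $\psi$, integration by parts along $\bX_{a(x)}$ gives $\norm{\inp{\check\xi}^j\vG\psi}\le C_jT^C$ for all $j$. We apply this to $\phi(t)$ for $0\le t\le T^2$. Choose $j(T)\to\infty$ so slowly that $C_{j(T)^2}\le T$ and $\kappa:=T^{1/j(T)}\to\infty$. Then $\kappa$ is slow, and all $\check\xi$-moments of $|\vG\phi(t)|^2$ over $|\check\xi|>\kappa$ are negligible. We define
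\[
[h]_t=\int_{|\check\xi|\le\kappa}h(x,\check\xi)\,|\vG\phi(t)|^2\,\d x\,\d\xi,\qquad\int h\,\d\sm=\int_0^{T^2}\e^{-t/T}[h]_t\,\d t.
\]

A bounded smooth symbol $g$ is \emph{adapted} if it has two properties. Its derivatives of order at most two are bounded by a power of $T\inp\xi$. Moreover, for some slow $u$ and all $b$, it is independent of $(x^b,\xi^b)$ in the region $|x^b|\le us^3$. Then $g$ and $\bD g$ are unchanged when $\xi$ is replaced by $\check\xi$. For this reason, in this section and in Section \ref{sec:loc}, \emph{inequalities for symbols are only claimed for $|\xi|\le3\kappa$}.

For adapted $g$ and tempered $\psi$ we have
\begin{equation}\label{eq:kinetic}
\i[p^2,\Op(g)]\psi=\Op\big(2\xi\cdot\nabla_xg-s^{-2}\nabla_x\cdot\nabla_\xi g\big)\psi+O(T^{-\infty}).
\end{equation}
To see this, apply $-\i(\nabla_z-\nabla_{z'})\cdot(\nabla_z+\nabla_{z'})$ to the kernel of $\Op(g)$ and integrate by parts. One uses that $\nabla\varphi+z\varphi/s^2$ is negligible and has compact support.

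\begin{lemma}\label{lem:transport}
Let $g$ be adapted. Put $S_b=\{\nabla_{\xi^b}g\ne0,\ |\xi|\le2\kappa\}$ and
\[
\err(g)=s^{-2}|\nabla_x\cdot\nabla_\xi g|+\sum_b|x^b|^{-1-\mu}\one_{S_b^+}.
\]
Then, for $0\le t\le T^2$,
\[
\Big|\tfrac{\d}{\d t}\inp{\phi(t),\Op(g)\phi(t)}-[\bD g]_t\Big|\le C[\err(g)]_t+O(T^{-\infty}).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:kinetic} it remains to estimate $[V_b,\Op(g)]$. If a symbol does not depend on $\xi^b$, its operator commutes with all functions of $x^b$. Since $\varphi$ has compact support, it follows that the part of $V_b$ supported in $|x^b|\le s^{5/2}$ commutes exactly with $\Op(g)$. This part contains the singularities.

Cut the rest into smooth dyadic pieces $V^D$ supported where $|x^b|\sim D$. The operator $Q=D^{1+\mu}[V^D,\Op(g)]$ is bounded, local and antisymmetric. We have $Q\varphi_{x,\xi}=0$ unless $|x^b|\sim D$. If $\nabla_{\xi^b}g=0$ on $\{(x,\xi)\}^+$, then $g$ agrees there with a bounded symbol independent of $\xi^b$, so $Q\varphi_{x,\xi}$ is negligible. Let $Z$ be the set of the remaining points. Schur's test gives
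\[
|\inp{\phi(t),Q\phi(t)}|\le C\norm{\one_Z\vG\phi(t)}^2+O(T^{-\infty}).
\]
If $(x,\xi)\in Z$ and $|\check\xi|\le\kappa$, then $(x,\check\xi)\in S_b^+$. Summation over $D$ completes the proof.
\end{proof}

For time-independent $g$, integration gives
\begin{equation}\label{eq:integrated}
\int\bD g\,\d\sm=T^{-1}\int g\,\d\sm-[g]_0+O\Big(\int\err(g)\,\d\sm\Big)+O(T^{-\infty}).
\end{equation}

\subsection{An integral estimate for fast clusters}
For slow $u$ we put
\[
\varpi_u=T^{-1}+\sum_{a,c}|x^c|^{-1}\,\one\big(\rho_a\geq us^3,\ |\xi_a^c|\geq u\big).
\]
This weight is unchanged when $\xi$ is replaced by $\check\xi$. Its supremum over $\{(x,\xi)\}^+$ is at most $2\varpi_{u/2}(x,\xi)$. By Lemma \ref{lem:Yaf} iii),
\begin{equation}\label{eq:weight}
m_c^{-1}\le\varpi_{u/4}\quad\text{where }M_c\geq u\text{ and }\rho_c\geq m_c\geq s^4.
\end{equation}

\begin{proposition}\label{prop:flux}
For every slow $u$ we have $\int\varpi_u\,\d\sm\lessapprox1$.
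\end{proposition}
\begin{proof}
\Step{I} Given $x$, put $a_0=a_{\min}$ and $a_{j+1}=a_j\vee b_j$, where $b_j\not\le a_j$ and $|x^{b_j}|=\rho_{a_j}(x)$. The numbers $\rho_{a_j}$ increase with $j$, so $|x^{a_{j+1}}|\le C\rho_{a_j}$.

Suppose that $\rho_a\geq us^3$ and $|\xi_a^c|\geq u$. Let $i$ be the last index with $a_i\le a$, and let $l$ be the first index with $c\le a_l$. Then $\bX_a^c\subseteq\bX_{a_i}^{a_l}$. Hence $|\xi_{a_j}^{a_{j+1}}|\geq u/d$ for some $j$ with $i\le j<l$. Moreover $us^3\le\rho_{a_j}\le|x^c|$, because $b_i\not\le a$ and $c\not\le a_j$. It therefore suffices to prove
\begin{equation}\label{eq:resolved}
\int_Z|x^c|^{-1}\,\d\sm\lessapprox1,\qquad Z=\{\rho_a\geq us^3,\ |x^c|\le C_1\rho_a,\ |\xi_a^c|\geq u\},
\end{equation}
for all $a<c$, all constants $C_1$ and all slow $u$. We use downward induction on $c$.

\Step{II} Take $m$ and $M$ from Lemma \ref{lem:Yaf} with $C_0=4C_1/\delta_0$, and put
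\[
\omega=\chi_+(2|\xi_a^c|/u)\,\chi_+(2m/us^3)\,J_a(4C_1x/m),\qquad v=u^2/\kappa^2,\qquad P=M/v+\omega.
\]
Then $\omega=1$ on $Z$, and $|\bD\omega|\le C\kappa/m$. Where $0\le P\le3$ we have $|M|\le3v$. There Lemma \ref{lem:Yaf} ii) gives $\bD P\geq0$, and it gives $\bD P\geq1/m$ on $\supp\omega$.

For small constants $\tau>0$ define
\[
O_\tau=\{P\geq\tau,\ m\geq\tau us^3,\ \rho_c\geq\tau m\},\qquad I(\tau)=\int_{O_\tau}m^{-1}\,\d\sm.
\]
Let $\vartheta$ be smooth and increasing, equal to $\chi_+(2P/\tau)\e^P$ for $P\le2$ and constant for $P\geq3$. Consider the adapted symbol
\[
g=\vartheta(P)\,\Gamma(m)\,J_c(2x/\tau m),\qquad\Gamma(m)=\chi_+(2m/\tau us^3)\,(2-1/\log m).
\]
The two position cutoffs equal one on $O_\tau$ and on $\supp\omega$.

Where $M\geq\tau v/4$, the derivatives of $\vartheta(P)$ and $\Gamma(m)$ are both nonnegative. At the other points of $\supp g$ we have $\omega>0$ and $P\le2$. There $\vartheta'\geq\vartheta$, so these two derivatives together contribute at least $\vartheta/2m$. Consequently
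\[
\bD g\geq\frac{v}{Cm\log^2m}\,\one_{O_\tau}-\frac{C\kappa}m\,\one_Y,
\]
where $Y$ is the part of $\supp g$ on which the factor $J_c$ is not locally constant.

On $Y$ we have $\omega=0$, and hence $M\geq\tau v/2$. Moreover $\rho_c=|x^b|\sim m$ for some $b\not\le c$. By Lemma \ref{lem:Yaf} iii), $Y$ is covered by sets of the form \eqref{eq:resolved} with $c\vee b>c$ in place of $c$. So $\int_Ym^{-1}\,\d\sm\lessapprox1$ by induction. For $c=a_{\max}$ the set $Y$ is empty.

On $S_b$ we have $|x^b|\geq m/C$. Hence $\err(g)\lessapprox s^{-3\mu}m^{-1}\one_{O_{\tau'}}$ with $\tau'=\delta_0\tau/4$. The region $m\geq T$ contributes $O(1)$ to $I(\tau)$. Now \eqref{eq:integrated} gives
\[
I(\tau)\lessapprox1+s^{-3\mu}I(\tau').
\]
Since $I=O(T)$, finitely many iterations yield $I(\tau)\lessapprox1$. This proves \eqref{eq:resolved} on $Z\cap\{M\geq0\}$. For $Z\cap\{M\le0\}$ we use $g(x,-\xi)$ in the same way.
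\end{proof}

\section{Asymptotic clustering of waves with small angular momentum}\label{sec:cluster}

From now on we also assume Condition \ref{cond:G}. We call a two-dimensional subspace $\Pi\subseteq\bX$ \emph{admissible} if each map $\Pi\ni x\mapsto x^b$ is either zero or injective. Let $a(\Pi)$ be the largest $a$ with $\Pi\subseteq\bX_a$. For $a<c$, Condition \ref{cond:G} says that $\dim\bX_a^c\geq2$ and that a generic plane in $\bX_a^c$ is admissible. A generic plane in $\bX_a$ has $a(\Pi)=a$.

In this section $\Pi$ is admissible and $a=a(\Pi)$. We denote the $\Pi$-components of $x$ and $\xi$ by $y$ and $\eta$, and we identify $\Pi$ with $\mathbb C$. The angular momentum $L=y\wedge p_y$ commutes with $H_a$. The map $\vG$ intertwines $\e^{\i\alpha L}$ with the simultaneous rotation of $y$ and $\eta$. Applying $L$ to $\varphi_{x,\xi}$ gives
\begin{equation}\label{eq:L}
\vG L=(y\wedge\eta)\vG+\sum_{j=1}^4O\big(s|\eta|+|y|/s\big)\vG_j,
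\end{equation}
where the $\vG_j$ are uniformly bounded transforms with other windows.

\subsection{Removal of the colliding directions}
In this subsection the large parameter is called $\ell$, and we write $\norm w_\ell=\norm w+\ell^{-1}\norm{Lw}$.

\begin{lemma}\label{lem:screen}
There are an exponent $\nu$, a power $s_\ell$ of $\ell$, and contractions $B=B_\ell=\Op(\sigma)$, formed with $s=s_\ell$, with the following property. Let $D\geq\ell^\nu$. Suppose that $w$ is tempered for $H_a$ and that $\one(|y|\le D)w$ and $\one(|p_y|\le1/\ell)w$ are negligible. Then, with $\vE=HB-BH_a$,
\begin{align*}
\norm{(1-B)w}&\le C\ell^{-9}\norm w_\ell+O(\ell^{-\infty}),\\
\norm{\vE w}&\le C\ell^{-9}D^{-1}\norm w_\ell+O(\ell^{-\infty}).
\end{align*}
If $w$ is concentrated on $Z$, then $\vE w$ is concentrated on $Z^+\cap\{\rho_a\geq s_\ell^3\}$.
\end{lemma}
\begin{proof}
\Step{I} Put $\theta=\ell^{-12^{d+1}}$ and $s_\ell=\theta^{-2}$. For $e\le a$ put $\vartheta_e=\ell^{-12^{d_e}}$, so that $\vartheta_e\le\ell^{-144}$. Choose $\nu$ with $\ell^{\mu(\nu-1)}\geq\theta^{-8}$. In this proof $\check\xi$ is defined using only indices $\le a$. The vector $w$ is concentrated on
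\[
Z_0=\{|y|\geq D/2,\ |\eta|\geq1/2\ell,\ |\check\xi|\le\ell\}.
\]

For $b\not\le a$ choose a linear map $\lambda_b:\bX\to\Pi$ that depends only on $x^b$ and is the identity on $\Pi$. For $e\le a$ put $z=y-\lambda_b(x_e)$ and $\zeta=\eta-\lambda_b(\xi_e)$. These are the position and momentum of a possible target, and they do not depend on $(y,\eta)$. The quantities
\[
P=y\bar\zeta-\bar z\eta,\qquad Q=(y-z)\wedge(\eta-\zeta)=y\wedge\eta+z\wedge\zeta+\operatorname{Im}P
\]
are annihilated by $\bD$, and so are $y\wedge\eta$ and $\eta-\zeta$.

Let $J_e^a$ be the function $J_e$ of Lemma \ref{lem:Graf} for the subsystem $a$, and put $\iota_e=J_e^a(\ell x^a/\vartheta_e|y|)$. We define
\begin{align*}
\beta_0&=\chi_+\big(|y\wedge\eta|/\theta|y|\big),\qquad\beta'_{b,e}=\iota_e\,\chi_-\big(|\eta-\zeta|/\vartheta_e^4\big),\\
\beta''_{b,e}&=\iota_e\,\chi_-\big(|z|/2|y|\big)\,\chi_+\big(4|P|/\vartheta_e^4|y|\big)\,\chi_-\big(|Q|/\ell^2\vartheta_e^{12}|y|\big),\\
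\sigma&=\chi_+\big(|y|/\ell^{\nu-1}\big)\,J_a\big(2x/\theta|y|\big)\prod_\beta(1-\beta),
\end{align*}
where the product runs over all the functions $\beta$ just listed. In the region $|x^b|\le\delta_0\theta|y|/2$, the symbol $\sigma$ vanishes if $b\not\le a$ and is independent of $(x^b,\xi^b)$ if $b\le a$. In particular $\sigma$ is adapted.

\Step{II} We show that the product vanishes at every point of $Z_0$ where $|x^b|\le2\theta|y|$ for some $b\not\le a$. The first two factors of $\sigma$ can then be omitted on $Z_0$.

We may assume $|y\wedge\eta|\le2\theta|y|$, since otherwise $\beta_0=1$. Let $e\le a$ be maximal with $|x^e|\le\vartheta_e^{12}|y|$. Since $\vartheta_{e'}^{12}\geq\vartheta_e$ for $e'>e$, the inequality \eqref{eq:join} gives $\iota_e=1$. Moreover $|y-z|\le C\vartheta_e^{12}|y|$, and hence $|Q|\le C\ell\vartheta_e^{12}|y|$. If $|\eta-\zeta|\le\vartheta_e^4$, then $\beta'_{b,e}=1$. Otherwise
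\[
|P|\geq|y||\eta-\zeta|-2|y\wedge\eta|-|y-z||\eta|\geq\vartheta_e^4|y|/2,
\]
and then $\beta''_{b,e}=1$.

\Step{III} A rotation by $\alpha$ multiplies $\eta$ and $P$ by $\e^{\i\alpha}$, and it fixes $\zeta$ and $Q-\operatorname{Im}P$. Hence, within $Z_0$, the supports of $\beta'_{b,e}$ and $\beta''_{b,e}$ meet each rotation orbit in a set of angles of measure at most $C\ell\vartheta_e^4$. For these $\beta$, Sobolev's inequality on the orbits and direct differentiation give
\[
\norm{\one_{Z_0\cap\supp\beta}\vG w}\le C\ell^{3/2}\vartheta_e^2\norm w_\ell,\qquad|\bD\beta|\le C\ell^2/(\vartheta_eD)\ \text{ on }Z_0.
\]
For $\beta_0$ we use \eqref{eq:L} and obtain
\[
\norm{\one_{Z_0\cap\supp\beta_0}\vG w}\le C\theta\norm w_\ell,\qquad|\bD\beta_0|\le C\ell/D\ \text{ on }Z_0.
\]
These estimates give the stated bounds for $(1-B)w$ and for $\Op(\bD\sigma)w$.

The second term in \eqref{eq:kinetic} is bounded by $Cs_\ell^{-2}\ell^2\theta^{-2}/D$ on $Z_0$. By Step I and the compact support of $\varphi$, each potential $V_b$ enters $\vE$ only through its values in $|x^b|\geq\theta|y|/C$. Its contribution is therefore at most $C(\theta D)^{-1-\mu}\norm w\le C\theta D^{-1}\norm w$, up to a negligible error. This proves the bound for $\vE w$. Each term of $\vE w$ arises from a local operator containing a symbol supported in $\supp\sigma$, which gives the last assertion.
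\end{proof}

\subsection{Existence of the cluster wave operators}
Given $\ell$ and $t_0$, put $\ell_j=2^j\ell$ and
\[
I_j=\{t\mid\ell_j^{\nu+1}\le\ell^{\nu+1}+t-t_0\le\ell_{j+1}^{\nu+1}\},\qquad j\geq0.
\]

\begin{corollary}\label{cor:Cook}
Let $w(t)=U_a(t,t_0)w(t_0)$. Suppose that for $t\in I_j$ the vector $w(t)$ satisfies the hypotheses of Lemma \ref{lem:screen} with $\ell_j$ in place of $\ell$ and with $D=\ell_j^\nu$, uniformly in $j$ and $\ell$. Then $\lim_{t\to\infty}U(0,t)w(t)$ exists. It differs from $U(0,t_0)w(t_0)$ by at most $C\ell^{-8}\norm{w(t_0)}_\ell+O(\ell^{-\infty})$.
\end{corollary}
\begin{proof}
On $I_j$ we have $\frac{\d}{\d t}U(0,t)B_{\ell_j}w(t)=\i U(0,t)\vE w(t)$. The norm $\norm{Lw(t)}$ is constant, and $|I_j|\le C\ell_j^{\nu+1}$. So $U(0,t)w(t)$ varies over $I_j$ by at most $C\ell_j^{-8}\norm{w(t_0)}_\ell+O(\ell_j^{-\infty})$. We sum over $j$.
\end{proof}

Let $a\ne a_{\max}$, and choose $\Pi$ with $a(\Pi)=a$. Consider the regular states for $H_a$ that are built from functions $\varphi$ with $\widehat\varphi\in C_{\rm c}^\infty(\{\eta\ne0\})$. They are dense. By Corollary \ref{cor:tempered} and non-stationary phase in $y$, their evolutions satisfy the hypotheses of Corollary \ref{cor:Cook} with $t_0=\ell^{\nu+1}$. Hence $W_a^+$ exists.

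We let $\vH_{\rm cl}$ be the closed span of the ranges of the $W_a^+$ with $a\ne a_{\max}$, and we let $\Pcl$ be the orthogonal projection onto it.

\subsection{Flux of waves with small angular momentum}
Let $\ell\geq s$ be a power of $T$. We fix an even probability density $\varrho\in C_{\rm c}^\infty((-1,1))$ and put
\[
\Theta=\int\ell\varrho(\ell\alpha)\,\e^{\i\alpha L}\,\d\alpha.
\]
This self-adjoint contraction commutes with $U_a$, and $\norm{L\Theta}\le C\ell$.

\begin{proposition}\label{prop:exit}
Suppose that $\Pi\subseteq\bX^c$ and $r=\ell^{\nu+1}\le T$. For slow $u$ and a constant $C_1$ let $h=r^{-1}|\eta|\one_E$, where
\[
E=\{r\le|y|\le2r,\ |x^c|\le C_1r,\ \rho_a\geq r/C_1,\ y\cdot\eta\geq0,\ u\le|\eta|\le\kappa\}.
\]
Then, with an absolute constant $C$,
\[
\limsup_{T\to\infty}\int_0^{T^2}\norm{h^{1/2}\vG\Theta\phi(t)}^2\,\d t\le C\norm{\Pcl\phi}^2.
\]
\end{proposition}
\begin{proof}
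We rename $T^2$ as $T$. Choose $\chi\in C_{\rm c}^\infty((0,T+1))$ with bounded derivatives and equal to one on $[1,T]$. The interval $[0,1]$ contributes $O(\kappa/r)$. So it suffices to bound the norm $\norm\Phi$ in $L^2(\d t\,\d x\,\d\xi)$ of $\Phi=\chi h^{1/2}\vG\Theta\phi$. We introduce
\[
F=\chi\,\Theta\,\chi_+(4|p_y|/u)\,\vG^*h^{1/2}\Phi,\qquad w(t)=\int_0^tU_a(t,t')F(t')\,\d t'.
\]
The factor $\chi_+$ changes $F$ only negligibly, so $\int\inp{\phi,F}\,\d t=\norm\Phi^2+O(T^{-\infty})$.

\Step{I} Under $U_a$ the variable $y$ moves freely. After a time $\tau\geq0$, a Gaussian packet that starts in $E$ has width $O(s+\tau/s)$ in $y$, and its centre obeys $|y+2\tau\eta|\geq\max(r,2\tau|\eta|)$. Therefore
\begin{equation}\label{eq:out}
\one\big(|y|\le(r+u(t-t'))/8\big)\,U_a(t,t')F(t')=O\big((T+t)^{-\infty}\big).
\end{equation}
For $t-t'\geq T^2$ we use here non-stationary phase and the exact support property $|p_y|\geq u/4$.

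Next cut $E$ into dyadic pieces $E_v$ on which $v\le|\eta|<2v$. By the same packet computation, $\one_{E_{v'}}\vG U_a(t,t')\vG^*\one_{E_v}$ is negligible unless $v\sim v'$ and $|t-t'|\le Cr/v$. Since $h\le2v/r$ on $E_v$, Schur's test gives for every interval $I$
\begin{equation}\label{eq:Kato}
\norm[\Big]{\int_IU_a(0,t)F(t)\,\d t}_\ell\le C\norm{\one_I\Phi}.
\end{equation}

\Step{II} The operator $\Theta\chi_+(4|p_y|/u)\Op(h)\Theta$ is a smooth function on $\Pi^\perp$ with values in the operators on $L^2(\Pi)$. Its derivatives, multiplied on either side by powers of $p_y$, have norm $\lessapprox1$. It involves only the values of $\phi$ in $\rho_a\geq r/2C_1$. Hence $F$ satisfies the hypothesis of Corollary \ref{cor:tempered} for $H_a$. The same holds for the pieces $F_l$ obtained from a smooth partition of unity in time, with $F_l$ supported in $[l,l+2]$. So $w$ and the corresponding solutions $w_l$ are tempered for $H_a$.

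We claim that for $t\le T+1$ the vector $w_l(t)$ is concentrated where $|x^c|\le C(r+\ell^{1/2}(t-l))$. Let $\mathbf n\in\bX^c$ be a unit vector, and put $z=\lambda\,\mathbf n\cdot(\nabla\vR)(x/\lambda)$ with $\lambda=2R_0/\delta_0$. Then $z-\mathbf n\cdot x$ is bounded, and $Q=\i[p^2,z]$ is symmetric and tangential. For tempered $v$ the inequality $\norm{Qv}\le\norm v^{1-1/j}\norm{Q^jv}^{1/j}$ gives
\[
\norm{Qv}\le\ell^{1/2}\norm v+O(T^{-\infty}).
\]
The Heisenberg derivative of $\chi_+(z-2C_1r-\ell^{1/2}(t-l))$ is $\sqrt{\chi_+'}\,(Q-\ell^{1/2})\sqrt{\chi_+'}$. Its expectation in $w_l$ is thus bounded above by a negligible quantity. Integration in time proves the claim.

\Step{III} Cut $w$ into smooth dyadic pieces $w_D$ supported in $D\le|y|\le4D$, where $r/32\le D\le T$, and one last piece supported in $|y|\geq T/2$. By \eqref{eq:out} the remainder is negligible, and only source times $t'\geq t-CD/u$ contribute to $w_D(t)$. So $w_D$ is concentrated where $|x^c|\le\ell D$. By \eqref{eq:Kato},
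\[
\int_0^{T+1}\norm{w_D(t)}_\ell^2\,\d t\lessapprox D\norm\Phi^2+O(T^{-\infty}).
\]

We now use the packets with $s=s_\ell$. By Lemma \ref{lem:screen}, $\vE w_D$ is concentrated on
\[
Y_D=\{\rho_a\geq s_\ell^3,\ |\eta|\geq u/16,\ |x^c|\le2\ell D\}.
\]
Since $\Pi\subseteq\bX_a^c$, Proposition \ref{prop:flux} gives $\int_0^{T+1}\norm{\one_{Y_D}\vG\phi}^2\,\d t\lessapprox\ell D$. Lemma \ref{lem:screen} and the Cauchy--Schwarz inequality then yield
\[
\int_0^{T+1}|\inp{\phi,\vE w_D}|\,\d t\lessapprox\ell^{-8}\norm\Phi+O(T^{-\infty}).
\]
The same bound holds for the last piece, where it suffices to use $\norm{\phi(t)}=\norm\phi$. It also holds for $\int|\inp{\phi,(1-B)F}|\,\d t$, because $(1-B)F$ is concentrated on $Y_r$ and $\norm{F(t)}_\ell\lessapprox r^{-1/2}\norm{\Phi(t)}$.

We integrate the identity $\frac{\d}{\d t}\inp{\phi,Bw}=\inp{\phi,BF}+\i\inp{\phi,\vE w}$ up to $t_0=T+1$ and obtain
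\[
\norm\Phi^2\le|\inp{\phi,U(0,t_0)w(t_0)}|+o(1)(1+\norm\Phi).
\]
By \eqref{eq:out}, and by Corollary \ref{cor:tempered} with $T+t$ in place of $T$, Corollary \ref{cor:Cook} applies to $w$. So $U(0,t_0)w(t_0)$ lies within $o(1)(1+\norm\Phi)$ of $\vH_{\rm cl}$. Its norm is at most $C\norm\Phi$ by \eqref{eq:Kato}. Hence $\norm\Phi\le C\norm{\Pcl\phi}+o(1)$.
\end{proof}

\section{Localization of states orthogonal to $\vH_{\rm cl}$}\label{sec:loc}

We fix the functions $m_b$ of Lemma \ref{lem:Yaf}, and we put $\nu_1=4\nu+5$. For $c\ne a_{\min}$ we define the outgoing flux of the isolated subsystem $c$ at scale $r$ by
\[
\vF_c(r,u)=\int_{O_c(r,u)}\frac{M_c}r\,\d\sm,\qquad O_c(r,u)=\{r\le m_c\le2r,\ M_c\geq u,\ \rho_c\geq r^{\nu_1}\}.
\]

\subsection{Observables that increase when clusters merge}
Fix $c$, and list the indices $b\le c$ as $b_0=a_{\min},\dots,b_k=c$ in such a way that $b_i<b_j$ implies $i<j$. Let $\Lambda_1\geq s^4$ be a power of $T$, and put $\Lambda_0=0$ and $\Lambda_{j+1}=\Lambda_j^{\nu_1+1}$ for $j\geq1$. Put $\chi_0=1$ and $\chi_j=\chi_-(m_{b_j}/\Lambda_j)$. For a symbol $G$ we define
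\[
G_i=G(t,x_{b_i},\xi_{b_i}),\qquad G^\sharp=\sum_{i=0}^kG_i\,\chi_i\prod_{l>i}(1-\chi_l).
\]
The coefficients of the $G_i$ add up to one. We consider two cases, in which $u$ is slow.
\begin{enumerate}[(A)]
\item $\supp G\subseteq\{M_c\geq u,\ m_c\geq\Lambda_k^2/2,\ \rho_c\geq2m_c\}$, and $\lambda=m_c$.
\item $c=a_{\max}$, and $\lambda=T\geq\Lambda_k^2$.
\end{enumerate}
In both cases we assume that $0\le G\le1$, that $G$ has polynomially bounded derivatives, and that the following two properties hold.
\begin{enumerate}[(G1)]
\item If $b\le c$ and $|x^b|\le u\lambda$, then $G(x_b,\xi_b)\geq G(x,\xi)$, with equality if $|\xi^b|\le u$.
\item $|\nabla_\xi G|+\lambda|\nabla_x\nabla_\xi G|\lessapprox1$.
\end{enumerate}

\begin{lemma}\label{lem:glue}
The symbol $G^\sharp$ is adapted, and $\err(G^\sharp)\lessapprox s^{-\mu}\varpi_{u/8}$. For every slow $v$,
\[
\bD G^\sharp\geq(\bD G)^\sharp-C\sum_{j=1}^k\frac{M_{b_j}}{\Lambda_j}\,\one_{O_{b_j}(\Lambda_j,v)}-Cv\varpi_u.
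\]
In case (A) the term $j=k$ is absent.
\end{lemma}
\begin{proof}
The $i$th coefficient is supported in
\[
Y_i=\{m_{b_i}\le2\Lambda_i,\ m_{b_l}\geq\Lambda_l\text{ for all }l>i\},
\]
where $m_{b_0}=0$. By \eqref{eq:join}, on $Y_i$ we have $|x^b|\geq\Lambda_{i+1}/C$ whenever $b\le c$ and $b\not\le b_i$. On $Y_i\cap\supp G_i$ we have $\rho_c\geq\lambda$ and $1/\lambda\le\varpi_{u/4}$. In case (A) this follows from Lemma \ref{lem:Yaf} i) and \eqref{eq:weight}.

Differentiating the coefficients in $G^\sharp$ produces the terms
\[
(G_j-G_i)\,\nabla\chi_j\;\chi_i\prod_{l>i,\ l\ne j}(1-\chi_l),\qquad i<j.
\]
Such a term is supported in $Y_i\cap Y_j$. On its support we have $b_i<b_j$, $\Lambda_j\le m_{b_j}\le2\Lambda_j$, $\rho_{b_i}\geq s^3$ and $\rho_{b_j}\geq2\Lambda_j^{\nu_1}$. These facts and Lemma \ref{lem:Yaf} i) show that $G^\sharp$ is adapted.

By (G1) we have $0\le G_j-G_i\le1$, and the difference vanishes for $|\xi_{b_i}^{b_j}|\le u$. Hence $1/\Lambda_j\le2\varpi_u$ on the support of the term. Now $\bD\chi_j\geq-C\max(M_{b_j},0)/\Lambda_j$. Distinguishing the cases $M_{b_j}\geq v$ and $M_{b_j}<v$ gives the lower bound for $\bD G^\sharp$. In case (A) both $G_i$ and $G_k$ vanish on $Y_k$. Together with (G2), the same facts give $|\nabla_x\nabla_\xi G^\sharp|\lessapprox\varpi_{u/4}$.

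Finally, suppose that $\nabla_{\xi^b}G_i\neq0$ at a point of $Y_i$. Then $b\not\le b_i$ and $|x^b|\geq s^3$. We claim that $|x^b|^{-1}\lessapprox\varpi_{u/4}$. For $b\not\le c$ this follows from $\rho_c\geq\lambda$. For $b\le c$ put $e=b\vee b_i$, so that $|x^e|\le C|x^b|$. By (G1) we have either $|x^e|\geq u\lambda$ or $|\xi_{b_i}^e|\geq u$. Both alternatives imply the claim, and the bound for $\err(G^\sharp)$ follows.
\end{proof}

To construct symbols with property (G1) we use a function $\gamma\in C_{\rm c}^\infty(\bX;[0,1])$ that equals one on the unit ball and satisfies
\begin{subequations}
\begin{gather}
\gamma(\zeta_b)\geq\gamma(\zeta),\quad\text{with equality if }|\zeta^b|\le\delta_0,\label{eq:gamma1}\\
-\zeta\cdot\nabla\gamma\geq\gamma\quad\text{where }\gamma\le1/2.\label{eq:gamma2}
\end{gather}
\end{subequations}
We take $\gamma=\gamma_0(\vR-C)$ with $C$ large. Here $\gamma_0$ decreases from $1$ to $0$ on $[0,1]$ and obeys $-\gamma_0'\geq\gamma_0$ where $\gamma_0\le1/2$. The two properties follow from Lemma \ref{lem:Graf} ii) and the convexity inequality $\zeta\cdot\nabla\vR\geq\vR-\vR(0)$.

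\begin{lemma}\label{lem:align}
Let $r$ be a power of $T$, and let $u$ and $u'$ be slow with $u'/u\to0$. On $\{|\xi^c|\geq u/8\}$ there is a smooth function $\Psi(x^c,\xi^c)\in[0,1]$ with the following properties.
\begin{enumerate}[i)]
\item $\Psi=1$ for $|x^c|\le3r$, and $\bD\Psi\geq0$.
\item For $m_c\geq r/2$ it obeys (G1) and (G2), with $\lambda=m_c$ and with $u'/\kappa^2$ in place of $u$.
\item If $\Psi\ne0$ and $m_c\geq r^2$, then $|\xi^c-x^c/2\tau|\le Cu'$ for some $\tau>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $l=3r+u'\tau$ and $\zeta=(x^c-2\tau\xi^c)/l$, and define
\[
\Sigma=\int_0^\infty\gamma(\zeta)\,\frac{\d\tau}l,\qquad\Psi=\chi_+(\kappa^2\Sigma).
\]
On the support of the integrand we have
\[
\tau\le C(|x^c|+r)/u,\qquad l\geq u'|x^c|/C\kappa,\qquad|\partial_\tau\zeta|\le C\kappa/l.
\]
The first two bounds and \eqref{eq:gamma1} give ii). If $m_c\geq r^2$, then $l\le2u'\tau$ on this support, which gives iii).

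If $\gamma(\zeta)\geq1/2$ for some $\tau$, then the third bound gives $\Sigma\geq1/C\kappa$, so $\Psi=1$ nearby. This applies to $|x^c|\le3r$ with $\tau=0$. Otherwise we use $(\bD+\partial_\tau)\zeta=-u'\zeta/l$ and \eqref{eq:gamma2} to obtain
\[
\bD\Sigma=\frac{\gamma(x^c/3r)}{3r}+u'\int_0^\infty(-\zeta\cdot\nabla\gamma-\gamma)\,\frac{\d\tau}{l^2}\geq0.\qedhere
\]
\end{proof}

\subsection{Bound for the outgoing flux}

\begin{proposition}\label{prop:emission}
Let $c\neq a_{\min}$, and let $r$ be a power of $T$ with $r^{2\nu_1}\le T$. If $s$ is a sufficiently small power of $T$, then for every slow $u$
\[
\limsup_{T\to\infty}\vF_c(r,u)\le C\norm{\Pcl\phi}^2.
\]
The constant $C$ does not depend on $\phi$ or $u$.
\end{proposition}
\begin{proof}
We use upward induction on $c$, and we write $m=m_c$ and $M=M_c$. Take $\Lambda_k=r^{1/2}$, and choose $s$ so small that $\Lambda_1\geq s^4$ and that the proposition holds for each $b_j$ with $1\le j<k$ at scale $\Lambda_j$. Put $\ell=r^4$ and $r_2=\ell^{\nu+1}=r^{\nu_1-1}$.

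By Proposition \ref{prop:flux} we can choose a slow $u'$ with $u'/u\to0$ and $u'\int\varpi_{u/16}\,\d\sm\to0$. We put $u''=u'/\kappa^2$, and we then choose a slow $v$ with $v\int\varpi_{u''/2}\,\d\sm\to0$. Let $\Psi$ be given by Lemma \ref{lem:align}, and put
\[
\omega=\chi_+(2M/u)\,J_c(4x_c/r^{\nu_1}).
\]
Then $\omega=1$ on $O_c(r,u)$, and $\bD\omega\geq-C\kappa r^{-\nu_1}$.

The symbols $G$ below contain the factor $\omega\Psi$ and are supported where $r/2\le m\le Cr_2$. Their other factors are unchanged by $(x,\xi)\mapsto(x_b,\xi_b)$ when $b\le c$ and $|x^b|\le\delta_1|x^c|/2$. So they fall under case (A), with $u''$ in place of $u$. By \eqref{eq:weight} we have $G^\sharp\le Cr_2\varpi_{u/8}$, and $r_2\le T^{1/2}$. Hence \eqref{eq:integrated}, Lemma \ref{lem:glue} and Proposition \ref{prop:flux} give $\int\bD G^\sharp\,\d\sm\le o(1)$. By the induction hypothesis and the choice of $v$, it follows that
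\begin{equation}\label{eq:monotone}
\int(\bD G)^\sharp\,\d\sm\le C\norm{\Pcl\phi}^2+o(1).
\end{equation}

\Step{I} We first transport the flux from the scale $r$ to the scale $r^2$. Let $\chi_*$ increase from $0$ to $1$ on $[1/2,3]$, with $\chi_*'>0$ on $[1,2]$. We apply \eqref{eq:monotone} to
\[
G=\omega\Psi\,\big(\chi_*(m/r)-\chi_+(m/r^2)\big).
\]
By Lemma \ref{lem:align} i) and \eqref{eq:weight} we obtain
\begin{equation}\label{eq:stage1}
\vF_c(r,u)\le C\int\mathsf j\,\d\sm+C\norm{\Pcl\phi}^2+o(1),\qquad\mathsf j=\omega\Psi^\sharp\,\frac M{r^2}\,\chi_+'(m/r^2).
\end{equation}

\Step{II} For each $b<c$ choose finitely many admissible planes that span $\bX_b^c$. Subdivide the function $\omega_b$ of Lemma \ref{lem:Yaf} iv) according to the direction of $x_b^c$. This gives a finite partition of unity by functions $\omega_\Pi$ of $x^c/|x^c|$, each associated with an admissible plane $\Pi$. They have the invariance of Lemma \ref{lem:Yaf} i). With $a=a(\Pi)$, on $\supp\omega_\Pi$ we have
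\[
|y|\geq m/C,\qquad\rho_a\geq\min(m/C,\rho_c).
\]
It suffices to bound each integral $\int\omega_\Pi\,\mathsf j\,\d\sm$.

Let $\sm_\Theta$ be defined like $\sm$, but with $\Theta\phi(t)$ in place of $\phi(t)$. Let $Z$ be the set of points with $|\check\xi|\le\kappa$ and $(x,\check\xi)\in\supp\omega_\Pi\mathsf j$. By \eqref{eq:L}, for $|\alpha|\le1/\ell$ the operator $\one_Z\vG(1-\e^{\i\alpha L})$ has norm $\lessapprox r^2/\ell=r^{-2}$. These rotations move the points of $Z$ by $O(r^{-2})$, so only the part of $\vG\phi(t)$ in $Z^+$ matters. Proposition \ref{prop:flux} therefore gives
\begin{equation}\label{eq:junction}
\int\omega_\Pi\,\mathsf j\,\d\sm\le2\int\omega_\Pi\,\mathsf j\,\d\sm_\Theta+o(1).
\end{equation}

\Step{III} We now transport the flux of $\Theta\phi$ to the scale $r_2$, using
\[
G=\omega\Psi\,\omega_\Pi\,\chi_+(m/r^2)\,\chi_-(|y|/r_2).
\]
We claim that \eqref{eq:monotone} holds for this symbol with $\sm_\Theta$ in place of $\sm$.

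The function $|\vG\Theta\phi|^2$ is bounded by an average of copies of $|\vG\phi|^2$ rotated by angles $|\alpha|\le1/\ell$. Near the support of $G^\sharp$ we have $\rho_a\geq|y|/C$. There such a rotation fixes $(x^b,\xi^b)$ for $b\le a$, multiplies the other distances $|x^b|$ by $1+O(1/\ell)$, and changes $\check\xi$ by $O(\kappa/\ell)$. It also preserves temperedness in this region. Only indices $b_j\le a$ occur there in Lemma \ref{lem:glue}, and its proof gave the margin $\rho_{b_j}\geq2\Lambda_j^{\nu_1}$. So the $\sm_\Theta$-integral of each error term in that lemma is bounded by a constant times the $\sm$-integral of the same term, with the threshold in $\varpi$ halved.

The equation for $\Theta\phi$ contains the additional source $\sum_{b\not\le a}[\Theta,V_b]\phi$. Near the support of $G^\sharp$ these potentials are smooth and of size $O(|y|^{-1-\mu})$. By locality on dyadic shells in $|y|$, and by \eqref{eq:weight}, the source contributes $O(r^{-\mu})\int\varpi_{u/16}\,\d\sm=o(1)$. This proves the claim.

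On $\supp G$ we have $|\xi^c-x^c/2\tau|\le Cu'$ by Lemma \ref{lem:align} iii). Since $\omega_\Pi$ is homogeneous of degree zero, it follows that $|\bD\omega_\Pi|\le Cu'/m$. This term contributes $o(1)$ by the choice of $u'$. Moreover $m/\tau=M+O(u')\geq u/4$, so that $y\cdot\eta\geq u|y|/C$. Hence the term containing the derivative of $\chi_-(|y|/r_2)$ is bounded in modulus by $Ch$. Here $h$ is as in Proposition \ref{prop:exit}, with $r_2$ and $u/C$ in place of $r$ and $u$. That proposition now gives
\[
\int\omega_\Pi\,\mathsf j\,\d\sm_\Theta\le C\int h\,\d\sm_\Theta+C\norm{\Pcl\phi}^2+o(1)\le C\norm{\Pcl\phi}^2+o(1).
\]
Together with \eqref{eq:stage1} and \eqref{eq:junction}, this completes the induction.
\end{proof}

\begin{corollary}\label{cor:confine}
For every $\psi\in\vH$ and every slow $u$,
\[
\limsup_{T\to\infty}\norm{\one(|x|\geq uT)\psi(T)}\le C\norm{\Pcl\psi}.
\]
\end{corollary}
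\begin{proof}
By density we may take $\psi=\phi$ regular. We use case (B) with $\Lambda_k^{2\nu_1}=T$, with $s$ sufficiently small, and with
\[
G=\gamma(\xi/u)\,\gamma\big((x-2t\xi)/uT\big),\qquad0\le t\le T.
\]
Then $\bD G=0$, and (G1) holds with $\delta_0u/3$ in place of $u$. At $t=0$ we have $G^\sharp=1$ for $|x|\le\Lambda_k/2$. Choose a slow $v$ with $v\int\varpi_{\delta_0u/3}\,\d\sm\to0$. Lemmas \ref{lem:transport} and \ref{lem:glue} and Propositions \ref{prop:flux} and \ref{prop:emission} give
\[
[G^\sharp]_T\geq\norm\phi^2-C\norm{\Pcl\phi}^2-o(1).
\]
At $t=T$ the symbol $G^\sharp$ is supported in $|x|\le CuT$. Since the slow function $u$ is arbitrary, the corollary follows.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

The existence of $W_a^+$ was shown in Section \ref{sec:cluster}. Let $\psi=W_a^+\varphi$ with $a\ne a_{\max}$. The free motion of $x_a$ gives
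\begin{equation}\label{eq:ballistic}
\lim_{\epsilon\to0}\limsup_{t\to\infty}\norm{\one(|x|\le\epsilon t)\psi(t)}=0.
\end{equation}
This property extends to all $\psi\in\vH_{\rm cl}$, so $\vH_{\rm wb}\perp\vH_{\rm cl}$. Conversely, $\vH_{\rm cl}^\perp\subseteq\vH_{\rm wb}$ by Corollary \ref{cor:confine}. Thus $\vH=\vH_{\rm wb}\oplus\vH_{\rm cl}$.

By induction on $d$, the theorem holds for each subsystem $a\ne a_{\max}$. The chain rule for wave operators then shows that the range of $W_a^+$ is spanned by the spaces $W_b^+(\vH_{\rm wb}^b\otimes L^2(\bX_b))$ with $b\le a$. So the spaces in the theorem span $\vH$.

It remains to see that they are orthogonal. For $\varphi\in\vH^a_{\rm wb}\otimes L^2(\bX_a)$ and $h\in C_{\rm c}(\bX)$ we have
\[
U(0,t)\,h(x/t)\,U(t,0)\,W_a^+\varphi\to W_a^+h(2p_a)\varphi.
\]
The distribution of the asymptotic velocity is therefore absolutely continuous on $\bX_a$. These distributions are mutually singular for different $a$, which gives the orthogonality.\qed

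\section{Proof of Theorem \ref{thm:main}}\label{sec:pp}

It suffices to show that $\vH_{\rm wb}=\vH_{\rm pp}$ in the periodic case. Indeed, applying this identity to all subsystems turns Theorem \ref{thm:general} into $\vH^+_{\rm wave}=\vH_{\rm pp}^\perp$. The orbit of each $u^\alpha$ is precompact, so $\vH^+_{\rm wave}\subseteq\vH^+_{\rm ener}\subseteq\vH_{\rm pp}^\perp$. On each channel, $U(1,0)$ is unitarily equivalent to a multiple of $\e^{-\i p_a^2}$ and is hence absolutely continuous.

Clearly $\vH_{\rm pp}\subseteq\vH_{\rm wb}$. For the converse we consider $\psi=(1-\Pcl)\phi$ with $\phi$ regular. Such vectors are dense in $\vH_{\rm wb}$.

\Step{I} By Theorem \ref{thm:energy} there is a slow $u$ with $u\sup_{0\le t\le T}\norm{\phi(t)}_{H^1}\to0$. Put $\lambda=uT$ and
\[
v_T(t)=(1+x^2/\lambda^2)^{-3/4}\phi(t).
\]
Write $\operatorname{Av}$ for $\limsup_{T\to\infty}T^{-1}\int_0^T\cdots\,\d t$. By \eqref{eq:ballistic}, and by Corollary \ref{cor:confine} with the slow function $t\mapsto\inf_{t\le T\le t^2}u(T)^2$, we have
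\begin{subequations}
\begin{equation}\label{eq:av1}
\operatorname{Av}\norm{v_T(t)-\psi(t)}^2=0.
\end{equation}
We claim that, for all $a$ and all large $R$,
\begin{equation}\label{eq:av2}
\operatorname{Av}\norm{v_T(t)}_{H^1}^2\le C,\qquad\operatorname{Av}\norm{\one(\rho_a\geq2R)\,p_av_T(t)}^2\le C/R.
\end{equation}
\end{subequations}

Let $f$ be either $R^2\vR(x/R)$ or $x^2/2$. Put $m=\lambda(\lambda^2+2f)^{1/2}$, $h=\lambda^2/m$ and $M=\i[p^2,m]$. Then $\nabla m=h\nabla f=O(\lambda)$. Since $\sqrt f$ is convex, we also have $\nabla^2m\geq h^3\nabla^2f$. By the choice of $u$, the expectations of $M$ in $\phi(t)$ and in $\wt\phi(t)$ are $o(T)$ on $[0,T]$.

For the first choice of $f$, the field $\nabla m$ is tangent to $\bX_b$ for $|x^b|\le\delta_0R$. Hence
\[
\i[H,M]\geq4p\cdot h^3\nabla^2f\,p-C/R-o(1).
\]
With Lemma \ref{lem:Graf} iii), integration in time gives the second bound in \eqref{eq:av2}.

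For $f=x^2/2$ we use instead
\[
\i[\wt H,M]\geq3p\cdot\nabla^2m\,p-2h\,x\cdot\nabla V-C.
\]
Where $|x^b|\le\lambda$ we have $\xi\cdot\nabla^2m\,\xi\geq h|\xi^b|^2/2$. By Condition \ref{cond:V} (2), the potential term is therefore bounded by $p\cdot\nabla^2m\,p+C$. This gives the first bound in \eqref{eq:av2}.

\Step{II} Fix an ultrafilter limit as $T\to\infty$. On the bounded measurable $\vH$-valued functions on $\R_+$ consider the form
\[
\lim T^{-1}\int_0^T\inp{v(t),v'(t)}\,\d t,
\]
and let $\mathcal M$ be the associated Hilbert space. The shift $(Sv)(t)=v(t+1)$ is unitary on $\mathcal M$. The spectral measure of $\psi(\cdot)$ for $S$ equals that of $\psi$ for $U(1,0)$. So we must show that $\psi(\cdot)$ lies in the pure point subspace of $S$.

On $\mathcal M$, the projections $\one(|x^b|\le R)$ increase to projections $E_b$ as $R\to\infty$. These commute, and $E_aE_b=E_{a\vee b}$ by \eqref{eq:join}. Hence the projections $P_a=E_a\prod_{b\not\le a}(1-E_b)$ add up to the identity. Each $P_a$ is the strong limit of
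\[
j_R=\chi_-(|x^a|/R)\prod_{b\not\le a}\chi_+(|x^b|/2R).
\]
By Duhamel's formula and \eqref{eq:H1},
\[
\norm{j_RU(t+1,t)v-U^a(t+1,t)j_Rv}\le CR^{-1}\norm v_{H^1}+2\norm{\one(\rho_a\geq2R)\,p_av}.
\]
Put $\psi_a=P_a\psi(\cdot)$. Inserting $v=v_T(t)$ and using \eqref{eq:av1} and \eqref{eq:av2}, we get $S\psi_a=U^a(t+1,t)\psi_a$.

\Step{III} Let $Y(t)=U^a(t-[t],0)$, where $[t]$ is the integer part of $t$, and put $\psi_a'=Y^*\psi_a$. Then $S\psi_a'=U^a(1,0)\psi_a'$. So the positive functional
\[
\mathcal L(\vH^a)\ni B\mapsto\inp{\psi_a',(B\otimes I)\psi_a'}_{\mathcal M}
\]
is invariant under conjugation by $U^a(1,0)$.

By the definition of $P_a$ and by \eqref{eq:av2}, the vector $\psi_a$ is approximated in $\mathcal M$ by its images under the operators $\one(|x^a|\le R)\one(|p^a|\le R')$, which are compact on $\vH^a$. Since $U^a(t,0)$ is strongly continuous on $[0,1]$, the vector $\psi_a'$ is approximated by its images under finite rank projections on $\vH^a$. The functional is therefore of the form $\operatorname{tr}(\gamma_aB)$ with a positive trace class operator $\gamma_a$, and $\gamma_a$ commutes with $U^a(1,0)$.

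The eigenspaces of $\gamma_a$ with nonzero eigenvalue are finite dimensional, so they are contained in $\vH^a_{\rm pp}$. The spectral measure of $\psi_a$ for $S$ has the Fourier coefficients $\operatorname{tr}(\gamma_aU^a(1,0)^j)$, and it is thus pure point. Hence $\psi(\cdot)=\sum_a\psi_a$ lies in the pure point subspace of $S$, and $\psi\in\vH_{\rm pp}$.\qed

\end{document}
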